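\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,esint}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Removable sets for Ricci curvature bounds]{Removable sets for Ricci curvature bounds\\ of H\"older continuous metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
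\subjclass[2020]{53C21, 53C23, 53C25, 35B60, 31B05}
\keywords{Einstein metrics, Hausdorff measure, Obstacle problem, RCD spaces, Removable sets}

\begin{document}

\begin{abstract}
We find the critical size of the singular sets that can be removed from a Ricci curvature bound when the metric is H\"older continuous. Let $0<\alpha<2$, and let a $C^\alpha$ metric on a closed $n$-manifold be smooth outside a closed set of zero $(n-2+\alpha)$-dimensional Hausdorff measure. If its Ricci curvature is at least $K$ there, then the metric is $\RCD(K,n)$. If it is Einstein there, then it is real analytic everywhere in harmonic coordinates. Both statements fail for sets of finite measure. The first one is a special case of a theorem on bounded measurable metrics that are approximated at the singular points, at a Dini rate, by metrics with a lower Ricci bound.
\end{abstract}

\maketitle

\section{Introduction}

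\subsection*{Objectives}
We study Riemannian metrics $g$ of low regularity on a smooth connected manifold $M$ of dimension $n\ge3$, under the assumption that
\begin{equation}\label{ric}
g\ \text{ is smooth and }\ \Ric_g\ge Kg\quad\text{in }\ M\setminus E,
\end{equation}
where $E\subset M$ is closed and $K\in\R$. We call $E$ removable in a class of metrics if, for every $g$ in that class, \eqref{ric} forces $(M,d_g,\vol_g)$ to be an $\RCD(K,n)$ space. The definitions are recalled in Section~\ref{ssec:setting}. The Bishop--Gromov inequality, the Laplacian comparison and the other consequences of a lower Ricci bound then hold on all of $M$. Our aim is to determine how large a removable set can be in the class $C^\alpha$, $0<\alpha<2$. Here $C^\alpha$ stands for $C^{0,\alpha}$ if $\alpha\le1$ and for $C^{1,\alpha-1}$ if $\alpha>1$.

\emph{Removability.} For harmonic functions the corresponding question was answered by Carleson~\cite{Ca}: if $0<\alpha<1$, a compact set is removable in $C^\alpha$ exactly when $\cH^{n-2+\alpha}(E)=0$. See~\cite{Sh} for subharmonic functions and~\cite{KZ} for equations of $p$-Laplace type.

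For Ricci curvature most of the theory concerns sets of zero capacity, whose dimension is at most $n-2$. Point singularities of Einstein metrics were treated in~\cite{SY}. Honda~\cite{Ho} showed that the Bochner inequality extends across a set of zero capacity once the eigenfunctions are known to have bounded gradient, and this approach was developed in~\cite{HS}. The $\RCD$ condition was obtained for stratified spaces in~\cite{BKMR}, for conical K\"ahler--Einstein metrics in~\cite{dBS}, and for certain bounded metrics with singularities of higher codimension in~\cite{DWWW}. Most recently, Antonelli and Sz\'ekelyhidi~\cite{AS} proved removability theorems for sets of Assouad codimension greater than two. In particular, they showed that continuous Einstein metrics extend smoothly across such sets.

Larger sets have been reached for metrics with weak derivatives. Jiang, Sheng and Zhang~\cite{JSZ} treated scalar curvature bounds, and the Ricci-flat rigidity case of the positive mass theorem, for $g\in W^{1,p}$ with $p>n$ and $\cH^{n-p/(p-1)}(E)<\infty$. For $g\in C^0\cap W^{1,2}$, distributional and synthetic Ricci bounds were identified by Mondino and Ryborz~\cite{MR}. A H\"older metric need not lie in $W^{1,2}$, and \eqref{ric} gives no a priori bound on its derivatives near $E$. To our knowledge, the removability of sets of dimension greater than $n-2$ was open for such metrics when $\alpha<1$. We show that Carleson's exponent is the critical one.

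\subsection*{Main result}
Fix a smooth background metric on $M$, which is used to define balls and Hausdorff measures. An \emph{$L^\infty$-metric} is a measurable metric comparable to the background one. Let $\omega:(0,\infty)\to(0,\infty)$ be such that
\begin{equation}\label{omega}
\omega\ \text{ is nondecreasing},\qquad \frac{\omega(t)}{t^{2}}\ \text{ is nonincreasing},\qquad
\omega_*(r):=\int_0^r\frac{\omega(t)}{t}\dd t<\infty .
\end{equation}
We measure $E$ by the Hausdorff measure $\cH^h$ with the gauge
\begin{equation}\label{gauge}
h(r):=r^{n-2}\,\omega_*(r).
\end{equation}
The regularity of $g$ enters only at the points of $E$, through the following condition.
\begin{itemize}
\item[(H)] There is $r_0>0$ such that for all $x\in E$ and $r\le r_0$ the ball $B_r(x)$ carries an $L^\infty$-metric $\gamma=\gamma_{x,r}$ with
\[
(1-\omega(r))\,g\le\gamma\le(1+\omega(r))\,g\quad\text{a.e.},\qquad \Ric_\gamma\ge-\frac{\omega(r)}{r^{2}}\quad\text{weakly}.
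\]
\end{itemize}
The weak bound is explained in Definition~\ref{def:weak}. For smooth $\gamma$ it follows from the classical one.

\begin{theorem}\label{T1}
Let $g$ be an $L^\infty$-metric on a closed manifold $M$ of dimension $n\ge3$, satisfying \eqref{ric} and {\rm(H)} with $\omega$ as in \eqref{omega}. If $\cH^h(E)=0$, then $(M,d_g,\vol_g)$ is an $\RCD(K,n)$ space.
\end{theorem}

\begin{corollary}\label{C1}
Let $0<\alpha<2$, and let $g$ be a $C^\alpha$ metric on a closed manifold of dimension $n\ge3$ that satisfies \eqref{ric}. If $\cH^{n-2+\alpha}(E)=0$, then $(M,d_g,\vol_g)$ is an $\RCD(K,n)$ space.
\end{corollary}

Under a two-sided bound the singularities disappear after a change of coordinates.

\begin{theorem}\label{T2}
Let $0<\alpha<2$, let $g$ be a $C^\alpha_\loc$ metric on a manifold $M$ of dimension $n\ge3$, and let $E\subset M$ be closed with $\cH^{n-2+\alpha}(E)=0$. Suppose that $g$ is smooth and has bounded Ricci curvature in $M\setminus E$. Then $g$ belongs to $W^{2,q}_\loc$ for all $q<\infty$ in harmonic coordinates. If $\Ric_g=\lambda g$ in $M\setminus E$ for a constant $\lambda$, then in these coordinates $g$ is a real analytic Einstein metric on the whole of $M$.
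\end{theorem}

\subsection*{Special cases}
We list some metrics that satisfy (H), and then discuss the size condition.

\subsubsection*{H\"older metrics}
Let $g\in C^\alpha$. In a chart around $x$ take $\gamma=g(x)$ if $\alpha\le1$, and let $\gamma$ be the first order Taylor polynomial of $g$ at $x$ if $\alpha>1$. These metrics have uniformly bounded curvature near $x$, and $|g-\gamma|\le Cr^\alpha$ in $B_r(x)$. So (H) holds with $\omega(r)=Cr^\alpha$, the gauge $h$ is a multiple of $r^{n-2+\alpha}$, and Corollary~\ref{C1} follows from Theorem~\ref{T1}.

\subsubsection*{Dini continuous metrics}
If $g$ has a concave modulus of continuity that satisfies the Dini condition, then (H) holds with $\gamma=g(x)$, and $h(r)=o(r^{n-2})$. Hence every closed set of $\sigma$-finite $\cH^{n-2}$ measure is removable. This includes submanifolds of codimension two. We do not know whether continuity alone suffices here.

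\subsubsection*{Perturbations of singular metrics}
The metric in Theorem~\ref{T1} may be discontinuous. Let $g=e^{2u}g_0$, where $u\in C^\alpha$, $\alpha\le1$, and the $L^\infty$-metric $g_0$ has a weak lower Ricci bound. For instance, $g_0$ may have flat edges of cone angle at most $2\pi$. Then (H) holds with $\gamma=e^{2u(x)}g_0$ and $\omega(r)=Cr^\alpha$.

\subsubsection*{Product sets and sharpness}
Write $\T^k$ for the flat $k$-dimensional torus.

\begin{theorem}\label{T3}
Let either $\alpha\in(0,2)\setminus\{1\}$ and $Z\subset\T^2$ be compact with $\cH^\alpha(Z)>0$, or $\alpha=1$ and $Z$ be the union of two parallel closed geodesics. Then there is a $C^\alpha$ metric on $\T^n$ that is smooth and flat outside $E=Z\times\T^{n-2}$ and is not $\RCD(K,N)$ for any $K\in\R$ and $N\in[1,\infty]$.
\end{theorem}

If $\cH^\alpha(Z)$ is zero, or finite, then so is $\cH^{n-2+\alpha}(E)$. Thus Corollary~\ref{C1} and the Einstein part of Theorem~\ref{T2} fail for sets of finite measure, for every $\alpha\in(0,2)$. Moreover, for $\alpha\ne1$ a product set is removable in $C^\alpha$ if and only if $\cH^{n-2+\alpha}(E)=0$. We do not claim that this condition is necessary for arbitrary $E$.

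\subsection*{Methods and remarks on the obstacle problem}
We never regularize $g$ or differentiate it across $E$. Instead we consider $w=|df|_g^2$, where $f$ solves a Poisson equation. By the Bochner formula, $w$ is a subsolution in $M\setminus E$ up to lower order terms. Comparison with the models $\gamma_{x,r}$ shows that $w$ is bounded and satisfies a sub-mean value inequality up to the error $\omega_*(r)$. The means are taken over the sets $D_r(y)$ of Caffarelli~\cite{Caf} and Blank--Hao~\cite{BH}, which replace balls for an operator
\begin{equation}\label{L}
L=\diver(a\nabla\,\cdot\,),\qquad a\ \text{ symmetric, measurable, }\ \Lambda^{-1}I\le a\le\Lambda I\ \text{ in }\R^n .
\end{equation}
They are described in Section~\ref{sec:mean}. The set $E$ is then removed by the following theorem.

\begin{theorem}\label{T4}
Let $\Omega\subset\R^n$, $n\ge3$, be bounded and open, and let $E\subset\Omega$ be relatively closed with $\cH^h(E)=0$. Let $u\in L^\infty(\Omega)$ be continuous in $\Omega\setminus E$ and satisfy $Lu\ge0$ weakly there. Suppose that there are $C_u,r_1>0$ such that
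\begin{equation}\label{submean}
u(y)\le\fint_{D_r(y)}u\dx+C_u\,\omega_*(r)
\end{equation}
for a.e.\ $y\in\Omega$ and all $r\le r_1$ with $B_{2r}(y)\subset\Omega$. Then $u\in W^{1,2}_\loc(\Omega)$ and $Lu\ge0$ weakly in $\Omega$.
\end{theorem}

To prove it we use the function itself as an obstacle, and we bound the Riesz measure of the solution on the contact set. This scheme is due to Kilpel\"ainen and Zhong~\cite{KZ}; see~\cite{CK} for a version with general growth. In those works the bound comes from the oscillation of the obstacle. Our obstacle may be discontinuous on $E$, and we derive the bound from the one-sided condition~\eqref{submean}. The last step of the proof of Theorem~\ref{T1}, from eigenfunctions to the $\RCD$ condition, follows~\cite{Ho}.

\subsection*{Organization}
Section~\ref{sec:prelim} fixes the notation and the metric measure structure. Section~\ref{sec:mean} collects what we need on mean value sets and Hausdorff measures. Theorem~\ref{T4} is proved in Section~\ref{sec:obs}, and Theorems~\ref{T1}--\ref{T3} in Section~\ref{sec:rem}.

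\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
The letters $c$ and $C$ denote positive constants that may change from line to line. They never depend on the centre or the radius of the ball under consideration. In a chart, $B_r(x)$ is a Euclidean ball, $\nabla$ is the Euclidean gradient and $\fint$ is the average with respect to Lebesgue measure. We write $\langle df,dF\rangle_g=g^{ij}\partial_if\,\partial_jF$. Weak sub- and supersolutions are understood to lie in $W^{1,2}_\loc$.

\subsection{Bounded measurable metrics}
For an $L^\infty$-metric $g$ in a chart, put
\[
\varrho_g:=\sqrt{\det g},\qquad a_g:=\varrho_g\,g^{-1}.
\]
The equation $\Delta_gf=F$ means that $\diver(a_g\nabla f)=\varrho_gF$ weakly, and inequalities are read in the same way.

\begin{definition}\label{def:weak}
Let $\gamma$ be an $L^\infty$-metric on an open set $U$, and let $\kappa\ge0$. We say that $\Ric_\gamma\ge-\kappa$ weakly in $U$ if the following holds. Whenever $V\subset U$ is open, $f\in W^{1,2}_\loc(V)$ and $F=\Delta_\gamma f$ is locally Lipschitz, we have $|df|_\gamma^2\in W^{1,2}_\loc(V)$ and
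\[
\tfrac12\Delta_\gamma|df|^2_\gamma\ge\langle dF,df\rangle_\gamma-\kappa|df|_\gamma^2\quad\text{weakly in }V.
\]
\end{definition}

If $\gamma$ is smooth, such a function $f$ lies in $W^{3,q}_\loc$ for all $q<\infty$, and the Bochner formula
\begin{equation}\label{bochner}
\tfrac12\Delta_\gamma|df|^2_\gamma=|\Hess f|_\gamma^2+\langle dF,df\rangle_\gamma+\Ric_\gamma(df,df)
\end{equation}
holds a.e.\ and weakly. So the classical bound implies the weak one. For singular examples, such as flat edges of angle at most $2\pi$, the weak bound follows from the local Bochner inequality on $\RCD$ spaces~\cite{ZZ}.

We shall use the local boundedness and Caccioppoli estimates \cite[Chapter~4]{HL} in the following form. If $a$ is as in \eqref{L}, $u\ge0$ and $\diver(a\nabla u)\ge-C_0r^{-2}u$ weakly in $B_{8r}$, then
\begin{equation}\label{moser}
\esssup_{B_{4r}}u+r\Big(\fint_{B_{2r}}|\nabla u|^2\dx\Big)^{1/2}\le C(n,\Lambda,C_0)\fint_{B_{8r}}u\dx .
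\end{equation}

\subsection{Functional setting}\label{ssec:setting}
Let $M$ be closed and let $g$ be an $L^\infty$-metric. We set
\[
d_g(x,y):=\sup\{f(x)-f(y):\ f\text{ is Lipschitz and }|df|_g\le1\text{ a.e.}\}.
\]
This distance is bi-Lipschitz equivalent to the background one. For continuous $g$ it is the usual length distance.

A compact metric measure space is $\RCD(K,N)$ if and only if the following three conditions hold; see \cite{AGS,AMS,EKS,CM} and \cite[Section~2]{Ho}. Its Cheeger energy is a quadratic form. Every Sobolev function with gradient at most $1$ has a $1$-Lipschitz representative. Finally, in the notation of our setting,
\begin{equation}\label{BE}
\frac12\int_M|df|_g^2\,\Delta_g\phi\dd\!\vol_g\ge\int_M\phi\Big(\frac{(\Delta_gf)^2}{N}+\langle d\Delta_gf,df\rangle_g+K|df|_g^2\Big)\dd\!\vol_g
\end{equation}
whenever $f,\Delta_gf,\phi\in W^{1,2}(M)$, $\phi\ge0$ and $\phi,\Delta_g\phi\in L^\infty(M)$.

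\begin{lemma}\label{lem:mms}
Suppose that $g$ is smooth outside a closed set $E$ of zero volume. Then $(M,d_g,\vol_g)$ is $\RCD(K,N)$ if and only if \eqref{BE} holds.
\end{lemma}

\begin{proof}
Near each point of $M\setminus E$, the distance $d_g$ coincides with the Riemannian distance $d$ of the smooth metric. Indeed, $d_g\le d$ is clear, and the functions $\min\{d(y,\cdot),\varepsilon\}$ with small $\varepsilon$ give the opposite inequality. Hence the $d_g$-slope of a Lipschitz function $f$ equals $|df|_g$ a.e.

The quadratic form $\frac12\int_M|df|_g^2\dd\!\vol_g$, with domain $W^{1,2}(M)$, is lower semicontinuous in $L^2$, and Lipschitz functions are dense in $W^{1,2}(M)$. So this form is the Cheeger energy, and $|df|_g$ is the minimal weak upper gradient. The Sobolev-to-Lipschitz property is immediate from the definition of $d_g$.
\end{proof}

\section{Mean value sets and Hausdorff measures}\label{sec:mean}

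In this section and the next one, $L$ is as in \eqref{L} and $n\ge3$. The words harmonic, subharmonic and superharmonic refer to $L$.

\subsection{Superharmonic functions}
Superharmonic functions are defined by lower semicontinuity and comparison with harmonic functions, as in \cite[Chapter~7]{HKM}. A locally bounded superharmonic function is a weak supersolution \cite[Corollary~7.20]{HKM}. If a family of superharmonic functions is bounded below, then the lower semicontinuous regularization of its infimum is superharmonic and agrees with the infimum a.e.\ \cite[Chapter~8]{HKM}.

By~\cite{LSW}, the Green function $G$ of $L$ in $\R^n$ is symmetric, is continuous off the diagonal, and satisfies
\begin{equation}\label{green}
c\,|x-z|^{2-n}\le G(x,z)\le C|x-z|^{2-n}.
\end{equation}
A nonnegative superharmonic function $v$ on $\R^n$ that tends to zero at infinity has the Riesz representation $v(x)=\int G(x,z)\dd\mu(z)$ at every point, with $\mu=-Lv$; see~\cite{HH}.

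\subsection{Mean value sets}

\begin{proposition}[{\cite[Theorem~6.3]{BH}; see also \cite[Theorem~3.1]{AB}}]\label{prop:mvt}
There are $\sigma=\sigma(n,\Lambda)\in(0,1)$ and sets $D_r(y)$, $y\in\R^n$, $r>0$, with
\begin{equation}\label{incl}
B_{\sigma r}(y)\subset D_r(y)\subset B_r(y),
\end{equation}
such that, for every weak subsolution $s$ in $B_{2r}(y)$, the function $t\mapsto\fint_{D_t(y)}s\dx$ is nondecreasing on $(0,r]$.
\end{proposition}

By \eqref{incl}, the means of a locally integrable function over $D_t(y)$ converge to its value at every Lebesgue point $y$ as $t\to0$. In particular, harmonic functions are equal to their means.

\begin{lemma}\label{lem:kernel}
There is $C_1=C_1(n,\Lambda)$ such that for all $y,z\in\R^n$ and $r>0$,
\[
\fint_{D_r(y)}G(x,z)\dx\le\min\{G(y,z),\,C_1r^{2-n}\}.
\]
\end{lemma}

\begin{proof}
The function $\min\{G(\cdot,z),k\}$ is a continuous weak supersolution, so its mean over $D_r(y)$ is at most $G(y,z)$. Letting $k\to\infty$ gives the first bound. The second one follows from \eqref{green} and \eqref{incl}.
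\end{proof}

\subsection{Properties of $\cH^h$}
We have $\cH^h(E)=\lim_{\delta\to0}\inf\sum_jh(r_j)$, where the infimum is taken over countable covers of $E$ by balls of radii $r_j\le\delta$. From \eqref{omega} we get, for $\lambda\ge1$ and $r\le1$,
\begin{equation}\label{doubling}
\omega(\lambda r)\le\lambda^2\omega(r),\quad \omega_*(\lambda r)\le\lambda^2\omega_*(r),\quad
r^2\le C\omega(r),\quad \sum_{j\ge0}\omega(2^{-j}r)\le C\omega_*(r).
\end{equation}
So $h$ is doubling and $h(r)\ge cr^n$ for $r\le1$. In particular, $\cH^h$-null sets have zero volume.

\begin{lemma}\label{lem:null}
Let $\mu$ be a nonnegative Radon measure, and let $Z$ be a Borel set with $\cH^h(Z)=0$. If $\mu(B_t(x))\le Ch(t)$ for all $x\in Z$ and $t\le t_0$, then $\mu(Z)=0$.
\end{lemma}

\begin{proof}
A ball of radius $r_j$ that meets $Z$ is contained in a ball of radius $2r_j$ centred on $Z$. Hence $\mu(Z)\le C\sum_jh(r_j)$ for every sufficiently fine cover of $Z$.
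\end{proof}

\section{The obstacle problem}\label{sec:obs}

\subsection{The solution and its contact set}
Let $\psi:\R^n\to[0,\infty)$ be bounded, upper semicontinuous and compactly supported. Let $\mathcal F$ be the family of superharmonic functions $\varphi$ on $\R^n$ with $\varphi\ge\psi$ everywhere. By the solution of the obstacle problem we mean the lower semicontinuous regularization $v$ of $\inf\mathcal F$. The next lemma is classical, and we include the short proof.

\begin{lemma}\label{lem:obs}
The solution $v$ is bounded and superharmonic, and $v\ge\psi$ a.e. If $v\not\equiv0$, then the contact set $S:=\{v\le\psi\}$ is a compact subset of $\{\psi>0\}$, and $v=\int G(\cdot,z)\dd\mu(z)$ for a finite measure $\mu\ge0$ concentrated on $S$.
\end{lemma}

\begin{proof}
The family $\mathcal F$ contains a constant and a multiple of $G(\cdot,0)$. So $v$ is bounded and superharmonic, tends to zero at infinity, and satisfies $v=\inf\mathcal F\ge\psi$ a.e. The set $S$ is closed because $v-\psi$ is lower semicontinuous. If $v\not\equiv0$, then $v>0$ everywhere by the minimum principle, and so $S\subset\{\psi>0\}$.

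It remains to show that $v$ is harmonic outside $S$. Every point outside $S$ lies in a ball $B$ such that $\psi<k<v$ on $\overline B$ for some constant $k$. If $\varphi\in\mathcal F$, then $\varphi>k$ on $\overline B$. Its Poisson modification in $B$ is therefore at least $k$ in $B$, and belongs to $\mathcal F$. Since $\mathcal F$ is closed under taking minima, $\inf\mathcal F$ is in $B$ the infimum of a downward directed family of nonnegative harmonic functions. Hence it is harmonic in $B$, and it coincides with $v$ there.
\end{proof}

\subsection{Growth of the Riesz measure}
Let $u$ be as in Theorem~\ref{T4}, and put
\[
\bar u(x):=\lim_{t\to0}\esssup_{B_t(x)}u .
\]
This function is bounded and upper semicontinuous. It equals $u$ in $\Omega\setminus E$, and hence a.e. Fix $\delta>0$, an open set $U\Subset\Omega$, and a function $H\in C(\overline U)$ that is harmonic in $U$ and satisfies $H\ge\bar u$ on $\partial U$. The set $\{x\in\overline U:\bar u(x)-H(x)\ge\delta\}$ is a compact subset of $U$. So
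\[
\psi:=(\bar u-H-\delta)_+\ \text{ in }U,\qquad \psi:=0\ \text{ in }\R^n\setminus U,
\]
is an admissible obstacle with support in $U$. Let $v$ be the corresponding solution. Then
\begin{equation}\label{above}
u\le v+H+\delta\quad\text{a.e.\ in }U.
\end{equation}

\begin{lemma}\label{lem:growth}
Suppose that $v\not\equiv0$, and let $S$ and $\mu$ be as in Lemma~\ref{lem:obs}. There is $\theta=\theta(n,\Lambda)>0$ such that
\[
\mu(B_{\theta r}(x_0))\le C\,h(r)
\]
whenever $x_0\in S$, $r\le r_1$ and $B_{3r}(x_0)\subset U$. If in addition $B_{2r}(x_0)\cap E=\emptyset$, then $\mu(B_{\theta r}(x_0))=0$.
\end{lemma}

\begin{proof}
Since $x_0\in S\subset\{\psi>0\}$, we have
\begin{equation}\label{contact}
v(x_0)\le\bar u(x_0)-H(x_0)-\delta .
\end{equation}
By the definition of $\bar u$, there are points $y_k\to x_0$ at which \eqref{submean} holds and such that $u(y_k)\to\bar u(x_0)$. We use \eqref{submean}, \eqref{above}, the mean value property of $H$ and Lemma~\ref{lem:kernel}. For large $k$ they give
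\begin{align*}
u(y_k)-H(y_k)-\delta&\le\fint_{D_r(y_k)}v\dx+C_u\omega_*(r)\\
&\le\int\min\{G(y_k,z),C_1r^{2-n}\}\dd\mu(z)+C_u\omega_*(r).
\end{align*}
The last integrand is bounded. As $k\to\infty$, it converges to $\min\{G(x_0,z),C_1r^{2-n}\}$ for every $z$. Recall that $v(x_0)=\int G(x_0,z)\dd\mu(z)$ is finite. Passing to the limit and using \eqref{contact}, we obtain
\begin{equation}\label{key}
\int\big(G(x_0,z)-C_1r^{2-n}\big)_+\dd\mu(z)\le C_u\omega_*(r).
\end{equation}
By \eqref{green} we can choose $\theta$ so that $G(x_0,z)\ge2C_1r^{2-n}$ for $z\in B_{\theta r}(x_0)$. Then \eqref{key} gives the first claim.

If $B_{2r}(x_0)\cap E=\emptyset$, then $u$ is a continuous weak subsolution in $B_{2r}(x_0)$. So \eqref{submean} holds at $y=x_0$ without the error term, and the same argument with $y_k=x_0$ gives \eqref{key} with zero on the right-hand side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
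Suppose that $v\not\equiv0$. The second claim of Lemma~\ref{lem:growth} shows that $\mu(S\setminus E)=0$. Since $S$ is a compact subset of $U$, the first claim and \eqref{doubling} give $\mu(B_t(x))\le Ch(t)$ for all $x\in S$ and all $t$ below a fixed threshold. By Lemma~\ref{lem:null}, $\mu(S\cap E)=0$. Thus $\mu=0$ and $v\equiv0$, a contradiction.

Therefore $v\equiv0$, and \eqref{above} yields $\bar u\le H+\delta$ in $U$. As $\delta$, $U$ and $H$ were arbitrary, $\bar u$ is subharmonic in $\Omega$. Being bounded, it is a weak subsolution.
\end{proof}

\section{Removable sets}\label{sec:rem}

\subsection{Auxiliary results}
In this subsection $\Omega\subset\R^n$ is a ball, $g$ is a uniformly elliptic measurable metric on $\Omega$, and $E\subset\Omega$ is relatively closed. We assume \eqref{ric} in $\Omega\setminus E$, and (H) for balls compactly contained in $\Omega$. We extend $a_g$ by the identity matrix outside $\Omega$ and put $L=\diver(a_g\nabla\,\cdot\,)$. Let
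\[
f\in W^{1,2}(\Omega),\qquad \Delta_gf=F\in L^\infty(\Omega),\qquad w:=|df|_g^2\in L^1(\Omega).
\]
We treat two cases at once, with the notation
\[
(\tilde F,\varepsilon(r)):=\begin{cases}(F,\ \omega(r))&\text{if $F$ is Lipschitz in $\Omega$},\\ (0,\ \omega(r)+r)&\text{otherwise}.\end{cases}
\]
In both cases $\tilde F$ is Lipschitz and $\sum_j\varepsilon(2^{-j})<\infty$. Constants may depend on $g$, $K$, $\omega$, $\|F\|_{L^\infty}$ and the Lipschitz constant of $\tilde F$.

We first show that $w$ is close to a subsolution at every small scale.

\begin{lemma}\label{lem:approx}
For every $\Omega'\Subset\Omega$ there is $r_1>0$ with the following property. For all $y\in\Omega'$ and $r\le r_1$ there is $s\in W^{1,2}(B_{2r}(y))$ with $Ls\ge0$ and
\[
\fint_{B_{2r}(y)}|w-s|\dx\le C\varepsilon(r)\,m,\qquad m:=1+\fint_{B_{8r}(y)}w\dx .
\]
\end{lemma}

\begin{proof}
All balls without an indicated centre are centred at $y$. Take $r_1\le1$ so small that $B_{24r}\Subset\Omega$, $16r\le r_0$ and $\omega(16r)\le1/2$. If $B_{8r}$ contains a point $x\in E$, let $\gamma$ be the restriction of $\gamma_{x,16r}$ to $B_{8r}$. Otherwise let $\gamma=g$. In both cases $\gamma$ is uniformly elliptic, and by \eqref{doubling},
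\begin{equation}\label{model}
|\gamma-g|+|a_\gamma-a_g|+|\varrho_\gamma-\varrho_g|\le C\omega(r),\qquad \Ric_\gamma\ge-C\omega(r)r^{-2}\ \text{ weakly in }B_{8r}.
\end{equation}

\noindent\textit{Comparison of the gradients.} Let $\tilde f\in f+W^{1,2}_0(B_{8r})$ solve $\Delta_\gamma\tilde f=\tilde F$. Then
\[
\diver\big(a_\gamma\nabla(f-\tilde f)\big)=\diver\big((a_\gamma-a_g)\nabla f\big)+\varrho_gF-\varrho_\gamma\tilde F .
\]
In both cases $r|\varrho_gF-\varrho_\gamma\tilde F|\le C\varepsilon(r)$. Testing with $f-\tilde f$ and using the Poincar\'e inequality, we get
\[
\fint_{B_{8r}}|\nabla(f-\tilde f)|^2\dx\le C\varepsilon(r)^2m .
\]
Put $\tilde w:=|d\tilde f|^2_\gamma$. We have
\[
|w-\tilde w|\le C\omega(r)|\nabla f|^2+C|\nabla(f-\tilde f)|\,\big(|\nabla f|+|\nabla\tilde f|\big),
\]
so the Cauchy--Schwarz inequality gives
\begin{equation}\label{ww}
\fint_{B_{8r}}|w-\tilde w|\dx\le C\varepsilon(r)m,\qquad \fint_{B_{8r}}\tilde w\dx\le Cm .
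\end{equation}

\noindent\textit{Change of the operator.} By Definition~\ref{def:weak}, \eqref{model} and the bound $1\le C\omega(r)r^{-2}$, we have $\tilde w\in W^{1,2}_\loc(B_{8r})$ and
\[
\diver(a_\gamma\nabla\tilde w)\ge-C\omega(r)r^{-2}(1+\tilde w)\quad\text{in }B_{8r}.
\]
Applying \eqref{moser} to $1+\tilde w$, we find that $\tilde w\le Cm$ in $B_{4r}$ and $\fint_{B_{2r}}|\nabla\tilde w|^2\dx\le Cm^2r^{-2}$. Hence, for some constant $C_2$,
\[
L\tilde w\ge\diver\big((a_g-a_\gamma)\nabla\tilde w\big)-C_2\,\omega(r)r^{-2}m\quad\text{in }B_{2r}.
\]
Let $z\in W^{1,2}_0(B_{2r})$ solve
\[
Lz=-\diver\big((a_g-a_\gamma)\nabla\tilde w\big)+C_2\,\omega(r)r^{-2}m .
\]
Testing with $z$ and using the Poincar\'e inequality gives
\[
\fint_{B_{2r}}z^2\dx\le Cr^2\fint_{B_{2r}}|\nabla z|^2\dx\le C\omega(r)^2m^2 .
\]
The function $s:=\tilde w+z$ satisfies $Ls\ge0$. By \eqref{ww}, it also satisfies the required estimate.
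\end{proof}

The means of $s$ are exactly monotone, so the errors can be summed over all scales.

\begin{lemma}\label{lem:bounded}
The function $w$ is locally bounded in $\Omega$. If $F$ is Lipschitz, then for every $\Omega'\Subset\Omega$ there are $C_w,r_1>0$ such that
\begin{equation}\label{wmean}
w(y)\le\fint_{D_r(y)}w\dx+C_w\,\omega_*(r)\qquad\text{for a.e. }y\in\Omega'\text{ and all }r\le r_1 .
\end{equation}
\end{lemma}

\begin{proof}
Let $y\in\Omega'$ be a Lebesgue point of $w$, and write $W(r):=\fint_{D_r(y)}w\dx$. We apply Proposition~\ref{prop:mvt} to the function $s$ of Lemma~\ref{lem:approx}. By \eqref{incl}, both $D_{r/2}(y)$ and $D_r(y)$ occupy a fixed proportion of $B_{2r}(y)$. Therefore
\begin{equation}\label{step}
W(r/2)\le W(r)+C\varepsilon(r)\Big(1+\fint_{B_{8r}(y)}w\dx\Big)\qquad\text{for }r\le r_1 .
\end{equation}
Put $t_j:=2^{-j}r_1$ and $A_j:=1+\max_{0\le i\le j}W(t_i)$, and fix an integer $k$ with $2^k\sigma\ge8$. For $j\ge k$ we have $B_{8t_j}(y)\subset D_{t_{j-k}}(y)\subset B_{2^kt_j}(y)$. Since $w\ge0$, it follows that $\fint_{B_{8t_j}(y)}w\dx\le CA_j$. Now \eqref{step} gives
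\[
A_{j+1}\le\big(1+C\varepsilon(t_j)\big)A_j\qquad\text{for }j\ge k .
\]
The series $\sum_j\varepsilon(t_j)$ converges, and $W(t_j)\to w(y)$. So
\[
w(y)\le CA_k\le C\big(1+r_1^{-n}\|w\|_{L^1(\Omega)}\big),
\]
which proves local boundedness.

If $F$ is Lipschitz, \eqref{step} now reads $W(r/2)\le W(r)+C\omega(r)$, with $C$ depending also on the local bound for $w$. We sum this over the radii $2^{-j}r$, $j\ge0$, and use \eqref{doubling} to obtain \eqref{wmean}.
\end{proof}

\begin{proposition}\label{prop:bochner}
Suppose that $F$ is Lipschitz and $\cH^h(E)=0$. Then $w\in W^{1,2}_\loc(\Omega)$ and
\begin{equation}\label{localBE}
\tfrac12\Delta_gw\ge\frac{F^2}{n}+\langle dF,df\rangle_g+Kw\quad\text{weakly in }\Omega .
\end{equation}
\end{proposition}

\begin{proof}
Fix a ball $\Omega'\Subset\Omega$, and let $b$ be the right-hand side of \eqref{localBE} multiplied by $2\varrho_g$. By Lemma~\ref{lem:bounded}, $|b|\le N_0$ a.e.\ in $\Omega'$ for some constant $N_0$. In $\Omega'\setminus E$ the function $w$ is continuous, and \eqref{bochner} and \eqref{ric} give $Lw\ge b$ there.

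Let $\zeta\in W^{1,2}_0(\Omega')$ solve $L\zeta=N_0$. It is a bounded continuous subsolution, so it satisfies \eqref{submean} without the error term. Together with \eqref{wmean}, this shows that $u:=w+\zeta$ satisfies the assumptions of Theorem~\ref{T4} in $\Omega'$. Hence $w\in W^{1,2}_\loc(\Omega')$, and $\nu:=Lw+N_0$ is a nonnegative Radon measure in $\Omega'$. Since $E$ has zero volume,
\[
\nu\ge\nu|_{\Omega'\setminus E}\ge(b+N_0)\dx .
\]
This is \eqref{localBE} in $\Omega'$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
By \eqref{doubling}, condition (H) holds for Euclidean balls in each chart of a finite atlas, with $\omega$ replaced by a multiple of itself. So the results of the previous subsection apply.

The space $W^{1,2}(M)$ embeds compactly in $L^2(M)$, so $L^2(M,\vol_g)$ has an orthonormal basis of eigenfunctions of $\Delta_g$. They are bounded by the De Giorgi--Moser theory, and hence Lipschitz by Lemma~\ref{lem:bounded}.

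Let $f$ be a finite linear combination of eigenfunctions. Then $\Delta_gf$ is Lipschitz. Proposition~\ref{prop:bochner} and a partition of unity show that $w=|df|_g^2$ lies in $W^{1,2}(M)$ and that
\[
-\frac12\int_M\langle dw,d\phi\rangle_g\dd\!\vol_g\ge\int_M\phi\Big(\frac{(\Delta_gf)^2}{n}+\langle d\Delta_gf,df\rangle_g+Kw\Big)\dd\!\vol_g
\]
for all nonnegative Lipschitz $\phi$. By density this holds for all nonnegative $\phi\in W^{1,2}(M)$. If $\Delta_g\phi\in L^\infty(M)$, an integration by parts gives \eqref{BE} with $N=n$.

Now let $f$ be any function with $f,\Delta_gf\in W^{1,2}(M)$, and let $f_k$ be the partial sums of its eigenfunction expansion. Then $f_k\to f$ and $\Delta_gf_k\to\Delta_gf$ in $W^{1,2}(M)$. Since $\phi$ and $\Delta_g\phi$ are bounded, \eqref{BE} passes to the limit. As $E$ has zero volume, Lemma~\ref{lem:mms} completes the proof.\qed

\subsection{Proof of Theorem~\ref{T2}}
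The statement is local, so we work in a chart. Harmonic coordinates $y=(y^1,\dots,y^n)$ exist near every point. Indeed, on a small ball one solves $\Delta_gy^i=0$ with the original coordinates as boundary values, and the Schauder estimates show that $y$ is a $C^{1,\beta}$ diffeomorphism near the centre, for some $\beta\in(0,1)$. Every harmonic chart has this regularity and is smooth outside $E$.

Let $f$ be a linear combination of the functions $y^i$, and let $w=|df|_g^2$. Condition (H) holds with $\omega(r)=Cr^\alpha$. By Proposition~\ref{prop:bochner}, after shrinking the chart, $w\in W^{1,2}$ and $\nu:=Lw+N_0$ is a nonnegative measure for some constant $N_0$.

\medskip
\noindent\textit{The measure $\nu$ does not charge $E$.} We claim that for every small ball $B_{2r}$, locally uniformly, there is a vector $\xi\in\R^n$ with
\begin{equation}\label{flux}
\fint_{B_{2r}}|a_g\nabla w-\xi|\dx\le Cr^{\alpha-1}.
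\end{equation}
If $\alpha<1$, then $w\in C^\alpha$ by the Schauder estimates. The Caccioppoli inequality for $w-\inf_{B_{4r}}w$, which uses only $Lw\ge-N_0$, gives \eqref{flux} with $\xi=0$.

If $\alpha>1$, then $f\in C^{2,\alpha-1}$. So $a_g\nabla w\in C^{0,\alpha-1}$, and \eqref{flux} follows.

If $\alpha=1$, then $f\in W^{2,2}_\loc$ and $L(\partial_kf)=-\diver((\partial_ka_g)\nabla f)$, where the vector field on the right is bounded. By Campanato's estimate~\cite{Cam}, $\nabla^2f\in\mathrm{BMO}_\loc$. The field $a_g\nabla w$ is the sum of a bounded term and of second derivatives of $f$ multiplied by H\"older continuous functions. So it lies in $\mathrm{BMO}_\loc$, which is \eqref{flux}.

Take $\eta\in C_c^\infty(B_{2r})$ with $0\le\eta\le1$, $\eta=1$ on $B_r$ and $|\nabla\eta|\le2/r$. Then
\[
\nu(B_r)\le-\int(a_g\nabla w-\xi)\cdot\nabla\eta\dx+N_0\int\eta\dx\le Cr^{n-2+\alpha}.
\]
By Lemma~\ref{lem:null}, $\nu(E)=0$. Hence the identity
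\begin{equation}\label{across}
\Delta_gw=2|\Hess f|_g^2+2\Ric_g(df,df)
\end{equation}
holds weakly across $E$. Its right-hand side is computed outside $E$ and is locally integrable.

\medskip
\noindent\textit{Regularity in harmonic coordinates.} We pass to the coordinates $y$. This $C^1$ change of variables preserves $W^{1,2}_\loc$ and the weak form of \eqref{across}. The matrix $P=(\langle dy^i,dy^j\rangle_g)$ is the inverse of $g$ in the new coordinates, and $P\in C^{0,\beta}\cap W^{1,2}_\loc$. Outside $E$, the entries of $\Hess y^i$ are Christoffel symbols up to sign, so they are bounded by $C|\nabla P|$. Polarizing \eqref{across} and using the bound on $\Ric_g$, we obtain the weak system
\begin{equation}\label{system}
\diver\big(a_g\nabla P^{ij}\big)=Q^{ij},\qquad |Q^{ij}|\le C\big(1+|\nabla P|^2\big).
\end{equation}
Here $a_g$ is a smooth function of $P$.

The rest is the standard freezing argument \cite[Chapters~III and~VI]{Gi}. On a ball $B_r$, let $P_0$ have the boundary values of $P$ and solve the homogeneous equation with $a_g$ frozen at the centre. The maximum principle gives $|P-P_0|\le Cr^\beta$. Testing \eqref{system} with $P-P_0$, we get
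\[
\int_{B_r}|\nabla(P-P_0)|^2\dd y\le Cr^\beta\,\Phi(r),\qquad \Phi(r):=\int_{B_r}\big(1+|\nabla P|^2\big)\dd y .
\]
So $\Phi(t)\le C\big((t/r)^n+r^\beta\big)\Phi(r)$ for $t\le r$, and iteration gives $\Phi(r)\le Cr^{n-\beta/2}$. Let $\Psi(r)$ be the integral of $|\nabla P-\fint_{B_r}\nabla P|^2$ over $B_r$. The same comparison gives
\[
\Psi(t)\le C(t/r)^{n+2}\Psi(r)+Cr^{n+\beta/2}.
\]
Hence $\nabla P$ is H\"older continuous. Then $Q$ is locally bounded and $a_g\in C^1$, so $P\in W^{2,q}_\loc$ for all $q<\infty$.

Finally, suppose that $\Ric_g=\lambda g$ outside $E$. Then $Q$ is a.e.\ equal to a fixed real analytic function of $(P,\nabla P)$. By the Schauder estimates, $g$ is smooth in the coordinates $y$. It is Einstein everywhere by continuity, and it is real analytic by \cite[Theorem~5.2]{DK}.\qed

\subsection{Proof of Theorem~\ref{T3}}
Let $\alpha\ne1$. By \cite[Chapter~8]{Ma}, there is a nonzero measure $\tau$ with $\tau(B_r)\le r^\alpha$ for all balls, concentrated on a compact subset of $Z$ of finite $\cH^\alpha$ measure. It has no atoms and is singular with respect to area. Split it as $\tau=\tau_1+\tau_2$, where $\tau_1$ and $\tau_2$ are mutually singular and have equal mass. If $\alpha=1$, let $\tau_1$ and $\tau_2$ be the length measures on the two geodesics.

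Let $\Delta_0$ be the flat Laplacian on $\T^2$, and let $\varphi$ solve $\Delta_0\varphi=\tau_1-\tau_2$. For $\alpha\ne1$, the usual estimate of the logarithmic potential over dyadic annuli gives $\varphi\in C^\alpha$, as in~\cite{Ca}. For $\alpha=1$, the function $\varphi$ is piecewise linear. In both cases $\varphi$ is a difference of continuous potentials, so $\varphi\in W^{1,2}(\T^2)$. The metric
\[
g:=e^{2\varphi}(dx_1^2+dx_2^2)+dx_3^2+\dots+dx_n^2
\]
is of class $C^\alpha$. It is smooth and flat outside $E$, because $\varphi$ is harmonic outside $Z$. In fact it is smooth outside a closed set of zero volume, so Lemma~\ref{lem:mms} applies.

Suppose that \eqref{BE} holds for some $K$ and $N$. Choose a small disc $V\subset\T^2$ with $\tau_1(V)>0$, and a function $f\in C^\infty(\T^2)$ equal to the coordinate $x_1$ on $V$. Let $\phi\in C_c^\infty(V)$ be nonnegative, and regard $f$ and $\phi$ as functions on $\T^n$. They are admissible in \eqref{BE}, because $\Delta_g=e^{-2\varphi}\Delta_0$ on functions of $(x_1,x_2)$ and $e^{-2\varphi}\in W^{1,2}\cap L^\infty$. On $V$ we have $\Delta_gf=0$ and $|df|_g^2=e^{-2\varphi}$. So \eqref{BE} becomes
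\[
\frac12\int_Ve^{-2\varphi}\Delta_0\phi\dx\ge K\int_V\phi\dx ,
\]
that is, $\Delta_0e^{-2\varphi}\ge2K$ in $V$. On the other hand, mollifying $\varphi$ and passing to the limit gives
\[
\Delta_0e^{-2\varphi}=4e^{-2\varphi}|\nabla\varphi|^2\dx-2e^{-2\varphi}(\tau_1-\tau_2).
\]
The singular part of this measure has the negative part $2e^{-2\varphi}\tau_1$, which is nonzero in $V$. This contradiction proves the theorem.\qed

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds, \emph{Ann. Probab.} 43 (2015), 339--404.

\bibitem{AMS} L. Ambrosio, A. Mondino, G. Savar\'e, Nonlinear diffusion equations and curvature conditions in metric measure spaces, \emph{Mem. Amer. Math. Soc.} 262 (2019), no. 1270.

\bibitem{AS} G. Antonelli, G. Sz\'ekelyhidi, Removability of non-isolated singularities for Einstein metrics and RCD spaces, arXiv:2609.01464.

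\bibitem{AB} N. Armstrong, I. Blank, Strong and weak mean value sets for elliptic operators: uniqueness and counterexamples, arXiv:2611.15988.

\bibitem{BKMR} J. Bertrand, C. Ketterer, I. Mondello, T. Richard, Stratified spaces and synthetic Ricci curvature bounds, \emph{Ann. Inst. Fourier} 71 (2021), 123--173.

\bibitem{BH} I. Blank, Z. Hao, The mean value theorem and basic properties of the obstacle problem for divergence form elliptic operators, \emph{Comm. Anal. Geom.} 23 (2015), 129--158.

\bibitem{dBS} M. de Borbon, C. Spotti, SNC K\"ahler--Einstein metrics and RCD spaces, arXiv:2601.18741.

\bibitem{Caf} L. A. Caffarelli, \emph{The obstacle problem}, Lezioni Fermiane, Scuola Normale Superiore, Pisa, 1998.

\bibitem{Cam} S. Campanato, Equazioni ellittiche del II ordine e spazi $\mathcal L^{(2,\lambda)}$, \emph{Ann. Mat. Pura Appl.} 69 (1965), 321--381.

\bibitem{Ca} L. Carleson, Removable singularities of continuous harmonic functions in $R^m$, \emph{Math. Scand.} 12 (1963), 15--18.

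\bibitem{CM} F. Cavalletti, E. Milman, The globalization theorem for the curvature-dimension condition, \emph{Invent. Math.} 226 (2021), 1--137.

\bibitem{CK} I. Chlebicka, A. Karppinen, Removable sets in elliptic equations with Musielak--Orlicz growth, \emph{J. Math. Anal. Appl.} 501 (2021), 124073.

\bibitem{DWWW} X. Dai, C. Wang, L. Wang, G. Wei, Singular metrics with nonnegative scalar curvature and RCD, arXiv:2412.09185.

\bibitem{DK} D. DeTurck, J. Kazdan, Some regularity theorems in Riemannian geometry, \emph{Ann. Sci. \'Ecole Norm. Sup.} 14 (1981), 249--260.

\bibitem{EKS} M. Erbar, K. Kuwada, K.-T. Sturm, On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces, \emph{Invent. Math.} 201 (2015), 993--1071.

\bibitem{Gi} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

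\bibitem{HL} Q. Han, F. Lin, \emph{Elliptic partial differential equations}, 2nd ed., American Mathematical Society, 2011.

\bibitem{HKM} J. Heinonen, T. Kilpel\"ainen, O. Martio, \emph{Nonlinear potential theory of degenerate elliptic equations}, Oxford University Press, 1993.

\bibitem{HH} R.-M. Herv\'e, M. Herv\'e, Les fonctions surharmoniques associ\'ees \`a un op\'erateur elliptique du second ordre \`a coefficients discontinus, \emph{Ann. Inst. Fourier} 19 (1969), 305--359.

\bibitem{Ho} S. Honda, Bakry--\'Emery conditions on almost smooth metric measure spaces, \emph{Anal. Geom. Metr. Spaces} 6 (2018), 129--145.

\bibitem{HS} S. Honda, S. Sun, From almost smooth spaces to RCD spaces, arXiv:2502.20998.

\bibitem{JSZ} W. Jiang, W. Sheng, H. Zhang, Removable singularity of positive mass theorem with continuous metrics, \emph{Math. Z.} 302 (2022), 839--874.

\bibitem{KZ} T. Kilpel\"ainen, X. Zhong, Removable sets for continuous solutions of quasilinear elliptic equations, \emph{Proc. Amer. Math. Soc.} 130 (2002), 1681--1688.

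\bibitem{LSW} W. Littman, G. Stampacchia, H. F. Weinberger, Regular points for elliptic equations with discontinuous coefficients, \emph{Ann. Scuola Norm. Sup. Pisa} 17 (1963), 43--77.

\bibitem{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{MR} A. Mondino, V. Ryborz, On the equivalence of distributional and synthetic Ricci curvature lower bounds, arXiv:2402.06486.

\bibitem{Sh} V. L. Shapiro, Subharmonic functions and Hausdorff measure, \emph{J. Differential Equations} 27 (1978), 28--45.

\bibitem{SY} P. D. Smith, D. Yang, Removing point singularities of Riemannian manifolds, \emph{Trans. Amer. Math. Soc.} 333 (1992), 203--219.

\bibitem{ZZ} H.-C. Zhang, X.-P. Zhu, Local Li--Yau's estimates on $\RCD^*(K,N)$ metric measure spaces, \emph{Calc. Var. Partial Differential Equations} 55 (2016), Art. 93.

\end{thebibliography}

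\end{document}
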